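\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Uniqueness for the planar Vlasov-Poisson system]{Sharp uniqueness criteria for the Vlasov-Poisson system in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study bounded integrable weak solutions of the two-dimensional Vlasov-Poisson system. In the Coulombian case every initial datum has exactly one such solution, with no condition on the macroscopic density, the energy or the moments. In the gravitational case, a bound $\|\rho\|_{L^p}\le C\Theta(p)$ implies uniqueness if and only if $\int^\infty\Theta(p)^{-1/2}\,dp=+\infty$. In particular quadratic growth in $p$ is allowed, and no higher power is. We also find the exact condition on the velocity moments of the initial datum. The uniqueness proofs rest on a cancellation in the gradient of the force field along the trajectories.
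\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to determine when uniqueness holds for the Vlasov-Poisson system in two dimensions,
\begin{equation}\label{VP}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\quad (t,x,v)\in[0,T]\times\R^2\times\R^2,\\
E=\gamma K*\rho,\qquad K(x)=x/|x|^2,\\
\rho(t,x)=\int f(t,x,v)\,dv.
\end{cases}
\end{equation}
Here $f$ is the distribution of the particles in phase space, $\rho$ is their macroscopic density and $E$ is the force field, which is Coulombian for $\gamma=1$ and gravitational for $\gamma=-1$. By a \emph{weak solution} we mean a nonnegative $f\in L^\infty([0,T],L^1\cap L^\infty(\R^4))$ satisfying \eqref{VP} and $f(0)=f_0$ in the sense of distributions. Initial data are always nonnegative elements of $L^1\cap L^\infty(\R^4)$.

\medskip

Global smooth solutions were obtained by Ukai and Okabe \cite{UO} in two dimensions, and by Pfaffelmoser \cite{Pf} and Lions and Perthame \cite{LP} in three dimensions. Weak solutions go back to Arsenev \cite{A}. Their uniqueness was proved by Robert \cite{R} under a compact support assumption, and by Loeper \cite{L} when $\rho$ is bounded. Later criteria take the form
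\begin{equation}\label{cond}
\sup_{t\in[0,T]}\ \sup_{p\ge1}\frac{\|\rho(t)\|_{L^p}}{\Theta(p)}<+\infty,
\end{equation}
where, here and below, $\Theta:[1,\infty)\to[1,\infty)$ is nondecreasing. Miot \cite{M} proved uniqueness for $\Theta(p)=p$ in two and three dimensions. Crippa, Inversi, Saffirio and Stefani \cite{CISS} extended this to an Osgood condition which, for regular $\Theta$, amounts to $\int^\infty(p\,\Theta(p))^{-1/2}dp=+\infty$. It allows $p(\ln p)^2$ but no power $p^{1+\eps}$. See \cite{HM,JR} for stability estimates, and \cite{N} for local well-posedness under fractional regularity in $v$.

In three dimensions, Huang, Wu and Xiong \cite{HWX} recently showed that the exponent in Miot's result is optimal for both signs. They prove uniqueness among finite energy solutions if $(\iint|v|^kf_0)^{1/k}\le Ck^{1/3}$, and give counterexamples for every larger power of $k$. In \cite[Remark 1.4]{HWX} they observe that the sign is decisive in the plane and announce a separate paper, without stating a result.

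Our first result removes the condition \eqref{cond} altogether in the Coulombian case.

\begin{theorem}\label{thm1}
Let $\gamma=1$ and $T>0$. For every initial datum there is exactly one weak solution on $[0,T]$. It satisfies $\rho\in L^1([0,T],L^p)$ for $1\le p<3$. Moreover, for every $M$ there are $T_0,C>0$ such that, if $f_0$ and $\tilde f_0$ are bounded by $M$ in $L^1$ and in $L^\infty$, the corresponding fields satisfy
$$\sup_{t\le T_0}\|E(t)-\tilde E(t)\|_{L^{2,\infty}}\le C\|f_0-\tilde f_0\|_{L^1}.$$
\end{theorem}

In the gravitational case we gain a full power of $p$ over \cite{M,CISS}.

\begin{theorem}\label{thm2}
Let $\gamma=-1$ and $T>0$, and assume that
\begin{equation}\label{osgood}
\int_1^\infty\frac{dp}{\sqrt{\Theta(p)}}=+\infty.
\end{equation}
For every initial datum there is at most one weak solution on $[0,T]$ satisfying \eqref{cond}.
\end{theorem}

We next give a condition on the initial datum alone. It yields uniqueness among all weak solutions.

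\begin{theorem}\label{thm3}
Let $\gamma=-1$ and let $\Theta$ satisfy \eqref{osgood}. If, for some $C_0$,
\begin{equation}\label{moments}
\forall k\ge1,\quad\iint|v|^kf_0\,dx\,dv\le(C_0\Theta(k))^{k/2},
\end{equation}
then for every $T>0$ there is at most one weak solution on $[0,T]$.
\end{theorem}

Existence for such data is known, see \cite{LP} and \cite[Theo. 1.2]{M}. With $\Theta(p)=p^2$ the theorem covers all data such that $\iint e^{c|v|}f_0<\infty$ for some $c>0$, whereas \cite{M} requires a Gaussian moment. An example is $f_0=\1_{\{|v|\le\ln_-|x|\}}$, for which $\rho_0=\pi(\ln_-|x|)^2$ and $\|\rho_0\|_{L^p}$ is of order $p^2$.

Finally, the last two theorems are optimal.

\begin{theorem}\label{thm4}
Let $\gamma=-1$ and assume that \eqref{osgood} fails. There exist $T>0$ and an initial datum satisfying \eqref{moments} which has two distinct weak solutions on $[0,T]$, both satisfying \eqref{cond}.
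\end{theorem}

We do not treat the three-dimensional case, where a gap smaller than any power of $p$ remains between \cite{CISS} and \cite{HWX}.

\medskip

We now describe the main ideas. The argument of \cite{M} loses a factor $p$ through the Calder\'on-Zygmund inequality. In the plane, however, a steady stream of particles with a given velocity has a one-dimensional density $\rho$. The gradient of its field is then $2\pi\gamma\rho\,n\otimes n$, where $n$ is normal to the stream, and no singular integral appears. Lemma \ref{lem:kernel} shows that along trajectories $\nabla E$ is a superposition of such terms, up to a time derivative and a harmless remainder. The size of these terms gives Theorem \ref{thm2}. Their sign gives Theorem \ref{thm1}: if $\gamma=1$, trajectories issued from one point cannot refocus in a short time, however large the density is. We obtain in this way an analogue of Yudovich's theorem for the Euler equations \cite{Y}, in a class defined by conserved norms only.

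Several tools are borrowed. Trading a singular kernel for a derivative along the trajectories is a device of Glassey and Strauss \cite{GS} for the Vlasov-Maxwell system. Dispersion is derived from a Jacobian bound as in \cite{BD}, and it is turned into a Strichartz estimate \cite{CP} by the multilinear method of \cite{BBGL}. Our Duhamel formula is that of \cite{LP} with the free flow replaced by a nonlinear one. The proof of Theorem \ref{thm2} follows the second-order Gronwall scheme of \cite{M}.

The architecture of the counterexample is that of \cite{HWX}: fast beams amplify the displacement of slow packets selected by their itineraries, and each packet perturbs the next one through its dipole field. What is new there is a planar amplifier made of focusing kicks, and a fixed point on pairs of solutions which reaches the exact threshold.

\medskip

Sections \ref{sec1} to \ref{sec4} contain the proofs of the four theorems, in order.

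\medskip

\noindent\textbf{Notation.} Constants $C,c>0$ may vary from line to line. In Section \ref{sec1} they depend only on a bound $M$ for the $L^1$ and $L^\infty$ norms of the distribution functions involved. In Sections \ref{sec2} and \ref{sec3} they may depend on $T$ and on the solutions, but not on $p$ or $k$. The canonical basis of $\R^2$ is $(e_1,e_2)$.

\section{Proof of Theorem \ref{thm1}}\label{sec1}

\subsection{Basic facts on weak solutions}
This paragraph and the next one hold for both signs. We take weak solutions to be weakly-$*$ continuous in time. We recall that $\|K*\rho\|_{L^{2,\infty}}\le C\|\rho\|_{L^1}$ and that, for $p>2$,
\begin{equation}\label{pot}
\||K|*\rho\|_{L^\infty}\le C\|\rho\|_{L^1}^{1/2}\|\rho\|_{L^\infty}^{1/2},\qquad
\||K|*\rho\|_{L^\infty}\le C_p\|\rho\|_{L^1\cap L^p}.
\end{equation}
If $\rho\in L^1([0,T],L^p)$ for some $2<p<\infty$, then $E\in L^1([0,T],L^\infty\cap W^{1,p}_{\rm loc})$. By DiPerna and Lions \cite{DL}, the linear transport equation with field $(v,E)$ then has a unique solution in $L^\infty([0,T],L^1\cap L^\infty)$. It is the image of $f_0$ by the measure preserving Lagrangian flow of $\dot X=V$, $\dot V=E(t,X)$.

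For an arbitrary weak solution set $\rho_R=\int_{R\le|v|\le2R}f\,dv\le CR^2$. By Fubini's theorem and \eqref{pot}, $\int|E|\rho_R\le CR\|\rho_R\|_{L^1}^{1/2}$. By dominated convergence,
\begin{equation}\label{flux}
\Phi(R):=\frac1R\int_0^T\!\!\int|E|\rho_R\,dx\,dt\longrightarrow0\quad\text{as }R\to\infty.
\end{equation}

\subsection{A decomposition of the kernel}
We identify $\R^2$ with $\mathbb C$, so that $\overline{K(z)}=1/z$. A dot denotes the real scalar product, and $\zeta\cdot\nabla$ a directional derivative. For $\eps>0$ let $d=(|z|^2+\eps^2)^{1/2}$ and
$$k_\eps(z)=\frac{\bar z}{d^2},\quad\psi_\eps(z)=\frac{\eps^2}{d^4},\quad
\Gamma_\eps(z,w)=\frac{k_\eps(z)\,\bar w}{|w|^2+d},\quad
\mathcal E(z,w)=\frac1{|z|(|w|^2+|z|)}.$$

\begin{lemma}\label{lem:kernel}
For all $\zeta\in\mathbb C$ we have, with absolute constants,
\begin{equation}\label{kernel}
\zeta\cdot\nabla k_\eps(z)=\zeta\,(w\cdot\nabla_z\Gamma_\eps)+\psi_\eps(z)\Big(\bar\zeta-\frac{\bar w^2\zeta}{|w|^2+d}\Big)+O(|\zeta|\mathcal E),
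\end{equation}
\begin{equation}\label{gamma}
|\Gamma_\eps|+\eps|\partial_\eps\Gamma_\eps|\le C(\mathcal E/|z|)^{1/2}\le C|z|^{-3/2},\qquad|\nabla_w\Gamma_\eps|\le C\mathcal E.
\end{equation}
Moreover $\|\mathcal E*f\|_{L^\infty(\R^4)}\le C\|f\|_{L^1\cap L^\infty}$.
\end{lemma}

\begin{proof}
We have $\zeta\cdot\nabla k_\eps=-\zeta k_\eps^2+\bar\zeta\psi_\eps$. Hence
$$w\cdot\nabla_z\Gamma_\eps=-k_\eps^2+\frac{\psi_\eps\bar w^2}{|w|^2+d}+\frac{k_\eps^2d}{|w|^2+d}-\frac{k_\eps\bar w\,(w\cdot\nabla d)}{(|w|^2+d)^2}.$$
Since $|k_\eps|\le1/d$ and $|\nabla d|\le1$, each of the last two terms is bounded by $\mathcal E$. This gives \eqref{kernel}, and \eqref{gamma} follows by differentiation. Finally, $\mathcal E\le1$ for $|z|\ge1$, while $\iint_{|z|\le1}\mathcal E^{5/4}=C\int_{|z|\le1}|z|^{-3/2}dz<\infty$.
\end{proof}

\subsection{Estimates on the trajectories of smooth solutions}
Let $\gamma=1$. By \cite{UO}, a nonnegative $g_0\in C_c^\infty(\R^4)$ generates a global $C^1$ solution $g$, compactly supported on bounded time intervals. Let $(X,V)(t;s,x,v)$ be its trajectory through $(x,v)$ at time $s$, and let $J=\partial_vX$. Then
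$$\ddot J=\nabla E_g(t,X)J,\qquad J(s)=0,\qquad\dot J(s)=\mathrm{Id}.$$

\begin{proposition}\label{prop:disp}
There is $T_0=T_0(M)\in(0,1]$ such that, for $0\le s<t\le T_0$:
\begin{enumerate}
\item[(i)] $|J^{-1}|\le8/(t-s)$, and $v\mapsto y=X(t;s,x,v)$ is a diffeomorphism of $\R^2$, whose inverse we denote by $v(x,y)$;
\item[(ii)] $\int_0^{T_0}\|\rho_g\|_{L^p}\,dt\le C_p$ for $1<p<3$;
\item[(iii)] all sections, at fixed $x$ or at fixed $y$, of the set
$$\mathcal B=\{(x,y):\det J(t;s,x,v(x,y))>4(t-s)^2\}$$
have area at most $C(t-s)^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P(t)=\||K|*\rho_g(t)\|_{L^\infty}$. We first work on an interval $[0,T']\subset[0,T_0]$ such that $\int_0^{T'}P\le1$.

\emph{Step 1: no refocusing.} Fix a trajectory $(X,V)$. Since $\rho_g$ is $C^1$ with compact support, we can fix $\eps$ such that $|\nabla E_g-\nabla\bar k_\eps*\rho_g|\le1$. Set
$$B(t)=\iint\Gamma_\eps(X(t)-y,V(t)-u)\,g(t,y,u)\,dy\,du,$$
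and write $z=X-y$, $w=V-u$. Lemma \ref{lem:kernel} and the Cauchy-Schwarz inequality give $|B|^2\le CP$. Relative accelerations are at most $2P$, so $\dot B=\iint(w\cdot\nabla_z\Gamma_\eps)g+O(P)$. For a unit vector $e$, take $\zeta=e$ in \eqref{kernel}, multiply by $e$ and take the real part. The term containing $\psi_\eps$ is then nonnegative. Integrating against $g$, we get
\begin{equation}\label{convex}
e\cdot\nabla E_g(t,X)e\ge\re(e^2\dot B)-C(1+P).
\end{equation}

Let $|\xi|=1$ and write $J\xi=re$ with $r>0$ and $|e|=1$, on the maximal interval after $s$ where $J\xi\ne0$. Then $r(s)=0$, $\dot r(s)=1$ and $\ddot r=r(|\dot e|^2+e\cdot\nabla E_ge)$. Since
$$\re(e^2\dot B)\ge\frac d{dt}\re(e^2B)-|\dot e|^2-|B|^2,$$
we infer from \eqref{convex} that
$$\ddot r\ge\dot\beta r,\qquad\beta=\re(e^2B)-C\int_s^t(1+P),\qquad\int\beta^2\,dt\le C.$$
Let $\mu=\exp\int_s^t\beta$. If $T_0$ is small, $1/2\le\mu^2\le2$. The function $\eta=\mu^2\frac d{dt}(r/\mu)=\mu(\dot r-\beta r)$ satisfies $\eta(s)=1$ and $\dot\eta\ge-\beta^2\mu r$. Let $\eta^*=\max_{[s,t]}\eta\ge1$. On $[s,t]$ we have $\mu r\le4T_0\eta^*$. Integrating from a point of maximum, we find
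$$\eta(t)\ge\eta^*(1-CT_0)\ge1/2$$
for $T_0$ small. Thus $r\ge(t-s)/8$, and $J\xi$ never vanishes. This bounds $J^{-1}$. By Hadamard's theorem, a $C^1$ map of $\R^2$ whose differential has a uniformly bounded inverse is a diffeomorphism. So (i) holds on $[0,T']$.

\emph{Step 2: integrability of the density.} Let $m=p'>3/2$, and let $\phi(t,x)\ge0$ satisfy $\|\phi(t)\|_{L^m}\le1$. Set $\phi_i=\phi(t_i,X(t_i;0,x,v))$. By Liouville's theorem and (i),
$$\iint(\phi_i\phi_j)^m\,dx\,dv\le64|t_i-t_j|^{-2}.$$
We write $\phi_1\phi_2\phi_3=\prod_{i<j}(\phi_i\phi_j)^{1/2}$. As $3/(2m)<1$, H\"older's inequality yields
\begin{align*}
\Big(\int_0^{T'}\!\!\int\rho_g\phi\Big)^3&\le C\int_{[0,T']^3}\iint g_0\,\phi_1\phi_2\phi_3\\
&\le C\int_{[0,T']^3}\prod_{i<j}|t_i-t_j|^{-1/m}\le C_p(T')^{3/p}.
\end{align*}
The last integral converges because $3/m<2$. By duality $\int_0^{T'}\|\rho_g\|_{L^p}\le C_p(T')^{1/p}$. With $p=5/2$ and \eqref{pot}, this gives $\int_0^{T'}P\le CT_0^{2/5}\le1/2$ for $T_0$ small. By continuity we may therefore take $T'=T_0$, which proves (i) and (ii).

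\emph{Step 3: the set $\mathcal B$.} We use the classical comparison argument for Jacobi fields. Since $\nabla E_g$ is symmetric, so is $U=\dot JJ^{-1}$, and $\dot U+U^2=\nabla E_g$. Hence $j=\sqrt{\det J}$ satisfies
$$\frac{j''}j=\frac12\diver E_g-\frac12\tr U^2+\frac14(\tr U)^2\le\pi\rho_g(t,X),\qquad j(s)=0,\quad j'(s)=1.$$
By (i), $\|\rho_g(t,X)j\|_{L^2(dv)}=\|\rho_g(t)\|_{L^2}$ for each $x$. Integrating twice and using (ii), we obtain $\|(j-(t-s))_+\|_{L^2(dv)}\le C(t-s)$. The section of $\mathcal B$ at $x$ thus has area
$$\int_{\{j>2(t-s)\}}j^2\,dv\le4\|(j-(t-s))_+\|_{L^2(dv)}^2\le C(t-s)^2.$$
The flow is symplectic, so the corresponding matrix for the backward flow from $t$ to $s$ is $-J^T$. The same argument run backwards bounds the sections at fixed $y$.
\end{proof}

\subsection{Comparison with a weak solution}

\begin{proposition}\label{prop:stab}
If $f$ is any weak solution and $g$ is as above, then for $t\le\min(T,T_0)$,
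$$\|E_f(t)-E_g(t)\|_{L^{2,\infty}}\le C\|f_0-g_0\|_{L^1}.$$
\end{proposition}

\begin{proof}
For $s<t$ define $\mathcal T_{t,s}h(y)=\int a(x,y)h(x)\,dx$, where
$$a(x,y)=\frac8{t-s}f(s,x,v(x,y)).$$
We claim that $\mathcal T_{t,s}$ is bounded on $L^{2,\infty}$, uniformly in $s$ and $t$. By (iii), the kernel $a\1_{\mathcal B}$ acts boundedly on $L^1$ and on $L^\infty$, hence on $L^{2,\infty}$. For $a_1=a\1_{\mathcal B^c}$, changing variables from $y$ to $v$ gives
$$\|a_1\|_{L^1(\R^4)}\le C(t-s),\qquad\|a_1\|_{L^\infty}\le C/(t-s).$$
Let $\|h\|_{L^{2,\infty}}\le1$ and $\la>0$. Cutting at height $2\|a_1\|_{L^\infty}/\la$, we write $h=h'+h''$ with $\|h'\|_{L^1}\le\la/\|a_1\|_{L^\infty}$ and $|h''|\le2\|a_1\|_{L^\infty}/\la$. Under $a_1$, the image of $h'$ is bounded by $\la$, and that of $h''$ has $L^1$ norm at most $C/\la$. So the image of $h$ exceeds $2\la$ on a set of area at most $C/\la^2$. The claim follows.

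Let $\delta E=E_f-E_g\in L^\infty([0,T],L^{2,\infty})$. Take $\phi,\chi\in C_c^\infty(\R^2)$ with $\1_{B(0,1)}\le\chi\le\1_{B(0,2)}$. We test the equation for $f$ with the compactly supported $C^1$ function $\phi(X(t;s,x,v))\chi(v/R)$, and let $R\to\infty$. The term containing $\nabla\chi$ disappears by \eqref{flux}, and we get
\begin{align*}
\int\phi\,(\rho_f-\rho_g)(t)={}&\iint\phi(X(t;0,x,v))(f_0-g_0)\\
&+\int_0^t\!\!\iint\nabla\phi(X)\cdot J\,\delta E(s,x)\,f(s,x,v)\,dx\,dv\,ds.
\end{align*}
Dominated convergence applies to the last term: since $|J|/\det J=|J^{-1}|$, the absolute value of its integrand has integral at most $\int_0^t\int|\nabla\phi|\,\mathcal T_{t,s}|\delta E(s)|$. We have thus shown that $(\rho_f-\rho_g)(t)=\nu-\diver W$, where
$$\|\nu\|_{L^1}\le\|f_0-g_0\|_{L^1},\qquad|W|\le\int_0^t\mathcal T_{t,s}|\delta E(s)|\,ds.$$
It follows that $\delta E(t)=K*\nu-2\pi\nabla\Delta^{-1}\diver W$, because both sides are curl free, belong to $L^{2,\infty}$ and have the same divergence. The Riesz transforms are bounded on the normable space $L^{2,\infty}$, so
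$$\|\delta E(t)\|_{L^{2,\infty}}\le C\|f_0-g_0\|_{L^1}+C\int_0^t\|\delta E(s)\|_{L^{2,\infty}}\,ds.$$
Gronwall's lemma concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Choose smooth solutions $g_j$ whose data converge to $f_0$ in $L^1$ and are bounded by $M$ in $L^1$ and $L^\infty$. By Proposition \ref{prop:stab}, their fields converge in $L^{2,\infty}$, uniformly on $[0,T_0]$, to some $E$. A subsequence of $g_j$ converges weakly-$*$ to some $f$. Velocities change by at most $\int_0^{T_0}P\le1$, so the $g_j$ are tight. Hence $E=K*\rho_f$, and $f$ is a weak solution. By Fatou's lemma, $\rho_f$ satisfies (ii).

By Proposition \ref{prop:stab} again, with $M$ enlarged if necessary, any weak solution with datum $f_0$ has the field $E$ on $[0,T_0]$. It therefore equals $f$ by \cite{DL}. The $L^1$ and $L^\infty$ norms are conserved, so both existence and uniqueness can be iterated up to time $T$. The stability estimate follows by letting $j\to\infty$ in Proposition \ref{prop:stab}. \qed

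\section{Proof of Theorem \ref{thm2}}\label{sec2}

\subsection{Estimate on the Lagrangian trajectories}
Let $f_1,f_2$ satisfy \eqref{cond} and have the same datum, which we may assume to be nonzero. Their fields are bounded, and they are transported by Lagrangian flows $(X_i,V_i)(t,a)$, $a\in\R^4$. For $\delta_0>0$ we set $d\mu=f_0\,da$ and
$$\delta(t,a)=\delta_0+\int_0^t|V_1-V_2|(s,a)\,ds,\qquad\mathcal D(t)=\int\delta(t,a)\,d\mu(a).$$
The function $\mathcal D$ is nondecreasing and of class $C^1$. The next estimate is the counterpart of \cite[Prop. 2.1]{M}, without the factor $p$.

\begin{proposition}\label{prop:gron}
There is $C$, independent of $\delta_0$, such that for all $p\ge4$,
$$\mathcal D'(t)\le C\mathcal D(t)+C\Theta(p)\int_0^t\mathcal D(s)^{1-2/p}\,ds.$$
\end{proposition}

\begin{proof}
For two labels $a,b$ let
$$z_i=X_i(a)-X_i(b),\quad w=\dot z_1,\quad\zeta=z_2-z_1,\quad\eps=\delta(a)+\delta(b).$$
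Then $|\zeta|\le\eps$, $|\dot\zeta|\le\dot\eps$ and $|\dot w|\le C$. Set
$$N_\eps(z)=\Big|\frac1z-k_\eps(z)\Big|=\frac{\eps^2}{|z|(|z|^2+\eps^2)}.$$
We have $|\nabla^2k_\eps|\le Cd^{-3}$, and $d$ varies by at most a factor $2$ on $[z_1,z_2]$. Also $\eps\psi_\eps\le\eps^2d^{-3}\le N_\eps$. Taylor's formula and \eqref{kernel} therefore give
$$\frac1{z_2}-\frac1{z_1}=\zeta\,(w\cdot\nabla_z\Gamma_\eps)+O\big(\eps\mathcal E+N_\eps(z_1)+N_\eps(z_2)\big),$$
where $\Gamma_\eps$ and $\mathcal E$ are evaluated at $(z_1,w)$. By \eqref{gamma},
$$\zeta\,(w\cdot\nabla_z\Gamma_\eps)=\frac d{dt}(\zeta\Gamma_\eps)+O\big(\eps\mathcal E+\dot\eps|z_1|^{-3/2}\big).$$
Now the conjugate of $(V_2-V_1)(t,a)$ equals $\gamma\int_0^t\int(1/z_2-1/z_1)\,d\mu(b)\,ds$, and $\zeta(0)=0$. Integrating its modulus in $a$, we obtain
$$\mathcal D'(t)\le C\iint\frac{\eps}{|z_1|^{3/2}}+C\int_0^t\!\!\iint\Big(\eps\mathcal E+\frac{\dot\eps}{|z_1|^{3/2}}+N_\eps(z_1)+N_\eps(z_2)\Big),$$
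the double integrals being taken with respect to $\mu\otimes\mu$.

The kernels $\mathcal E$ and $|z_1|^{-3/2}$ are symmetric in $(a,b)$. Their integrals in $b$ are bounded, by Lemma \ref{lem:kernel} and because $\rho_1$ is bounded in $L^1\cap L^5$. The first three terms thus contribute at most $C\mathcal D+C\int_0^t(\mathcal D+\mathcal D')\le C\mathcal D$.

Since $N_\eps$ increases with $\eps$, we have $N_\eps\le N_{2\delta(a)}+N_{2\delta(b)}$. By scaling, $\|N_\eps\|_{L^{p'}}\le C\eps^{1-2/p}$ uniformly in $p\ge4$, because $N_1\in L^1\cap L^{4/3}$. The inequalities of H\"older and Jensen give
$$\iint N_\eps(z_i)\le C\|\rho_i\|_{L^p}\int\delta^{1-2/p}\,d\mu\le C\Theta(p)\mathcal D^{1-2/p}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Replacing $\Theta(p)$ by $\int_p^{p+1}\Theta$, we may assume that $\Theta$ is continuous. Let $A\ge1$ and define $y=e^{-p(t)}$ by
$$p'=-A\sqrt{\Theta(p)},\qquad y(0)=2\mathcal D(0).$$
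By \eqref{osgood}, for small $\delta_0$ the function $p$ is defined and larger than $4$ on $[0,T]$, and $p(T)\to\infty$ as $\delta_0\to0$.

Suppose that $t$ is a first time at which $\mathcal D=y$, and let $p=p(t)$. On $[0,t]$ we have $y'\ge A\sqrt{\Theta(p)}\,y$, hence
$$\int_0^t\mathcal D^{1-2/p}\le\int_0^ty^{1-2/p}\le\frac{2e^2y(t)}{A\sqrt{\Theta(p)}}.$$
Proposition \ref{prop:gron} gives $\mathcal D'(t)\le C\sqrt{\Theta(p)}\,y(t)$. If $A>C$ this is less than $y'(t)$, a contradiction. So $\mathcal D(T)\le e^{-p(T)}$. Letting $\delta_0\to0$, we find that the flows agree $\mu$-almost everywhere, and $f_1=f_2$. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec3}

Let $f$ be any weak solution. We set
$$m(R)=\sup_{t\le T}\iint_{|v|\ge R}f(t),\qquad m_0(R)=\iint_{|v|\ge R}f_0\le CR^{-5}.$$
With $\chi$ as above, we test the equation with $\chi(v/R')-\chi(v/R)$. No cutoff in $x$ is needed, since $f$ is integrable and $v$ is bounded on the support. Letting $R'\to\infty$ and using \eqref{flux}, we get
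$$m(2R)\le m_0(R)+C\Phi(R).$$
In particular $m(R)\to0$ as $R\to\infty$.

To estimate $\Phi(R)$ more precisely, we split $E$ according to the speed of the particles that create it. By \eqref{pot}, the speeds below $\sqrt R$ contribute at most $C\sqrt R$ to $|E|$, and those between $\sqrt R$ and $R$ at most $CR\,m(\sqrt R)^{1/2}$. By Fubini's theorem, the speeds above $R$ contribute at most $m(R)\||K|*\rho_R\|_{L^\infty}\le CR\,m(R)^{3/2}$ to $\int|E|\rho_R$. Therefore
$$m(2R)\le CR^{-5}+C\big(R^{-1/2}+m(\sqrt R)^{1/2}\big)m(R).$$
For large $R$ this gives $(2R)^5m(2R)\le C+\frac12R^5m(R)$, whence $m(R)\le CR^{-5}$.

Let $M_k(t)=\iint|v|^kf(t)$. We use the interpolation inequality
\begin{equation}\label{interp}
\|\rho(t)\|_{L^{1+k/2}}\le CM_k(t)^{2/(k+2)},\qquad k\ge1,
\end{equation}
which follows by optimizing $\rho\le CR^2+R^{-k}\int|v|^kf\,dv$ in $R$. Since $M_4$ is bounded, $\rho$ is bounded in $L^3$. Hence $E$ is bounded and $f$ is transported by a flow with $|V-v|\le C$. By Minkowski's inequality and \eqref{moments}, $M_k(t)^{1/k}\le C\sqrt{\Theta(k)}$. Then \eqref{interp} gives $\|\rho(t)\|_{L^p}\le C\Theta(2p)$. As $\Theta(2\,\cdot)$ satisfies \eqref{osgood}, Theorem \ref{thm2} applies. \qed

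\section{Proof of Theorem \ref{thm4}}\label{sec4}

The datum is a sum of levels, each made of a fast beam and a slow packet. During a time window $I_k$, the beam of level $k$ crosses its packet and amplifies the difference between the packet's positions in the two solutions. The displaced packet then acts as a dipole on the packet of level $k-1$. Because \eqref{osgood} fails, infinitely many windows fit in a bounded time interval.

\subsection{An expanding map}
Let $\Lambda\ge10^5$, $\ell=1100/\Lambda$ and $Z=10\ell\,\mathbb Z\cap[-1,1]$. Fix $h_0\in C_c^\infty(\R)$ such that $h_0(x)=\Lambda(x-x^*)$ whenever $x^*\in Z$ and $|x-x^*|\le4\ell$. For $y,u\in\R^2$ set
$$h(y)=\big(h_0(y_1),\tfrac1{100}h_0(y_2)\big),\qquad\Psi(y,u)=(y+u+h(y),\,u+h(y)).$$
In this paragraph and the next, distances and Lipschitz constants of maps of $\R^4$ refer to the maximum norm $|\cdot|_\infty$. For $1\le j\le4$ let
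$$U_j=\{(y,u):\dist_\infty(y,Z^2)\le j\ell,\ |u|_\infty\le5+j\},$$
and let $\mathcal C=\{\zeta\in\R^4:|\zeta|_\infty\le2\zeta_1\}$.

\begin{lemma}\label{lem:map}
Let $\Psi_0,\dots,\Psi_{N-1}$ be maps such that $\Psi_n-\Psi$ is bounded by $1$ and $1$-Lipschitz on $[-10,10]^4$.
\begin{enumerate}
\item[(i)] The points $z_0$ whose orbit $z_{n+1}=\Psi_n(z_n)$ stays in $U_2$ for $0\le n\le N$ form a set of measure at least $c_0^{N+1}$, where $c_0=22000^{-2}$.
\item[(ii)] If $z\in U_3$, $\zeta\in\mathcal C$ and $|\zeta|_\infty\le\ell$, then
$$|\Psi_n(z+\zeta)-\Psi_n(z)-\Lambda\zeta_1(e_1,e_1)|_\infty\le(\Lambda/50+6)\zeta_1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
On each component of $U_4$, $h$ is affine with matrix $A=\mathrm{diag}(\Lambda,\Lambda/100)$. This gives (ii), and shows that $\Psi_n$ is $2\Lambda$-Lipschitz there.

Write $\Psi_n-\Psi=(R_n,R_n')$. Fix $u_0\in[-1,1]^2$ and an itinerary $y_0^*,\dots,y_N^*\in Z^2$, and set $y_N=y_N^*$. Consider, for $0\le n<N$, the equations
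\begin{align*}
y_n&=y_n^*+A^{-1}\big(y_{n+1}-y_n-u_n-R_n(y_n,u_n)\big),\\
u_{n+1}&=y_{n+1}-y_n+(R_n'-R_n)(y_n,u_n).
\end{align*}
If all $|y_n|_\infty\le2$ and $|u_n|_\infty\le6$, the first right-hand side is within $\ell$ of $y_n^*$ and the second is bounded by $6$. Brouwer's theorem gives a solution, which is an orbit in $U_1$. If $y_0$ is moved by at most $\ell(2\Lambda)^{-N}$, the orbit stays in $U_2$ and keeps its itinerary. There are at least $(10\ell)^{-2N-2}$ itineraries, and (i) follows by integrating in $u_0$.
\end{proof}

\subsection{Realization by a stream of particles}
Let $b(t,y,u)\ge0$ be smooth and compactly supported in $(0,1)\times\R^2\times\{1<|u|<2,\ u_1\ne0\}$, and extend it periodically in $t$. Set
\begin{align*}
\varrho(t,y)&=\int_{\R^2}\!\int_\R b(t,y+su,u)\,ds\,du,\\
F(t,y)&=-\int\big(K(y-y')-K(-y')\big)\varrho(t,y')\,dy'.
\end{align*}
With $n=u^\perp/|u|$, we can write $\int b(t,y+su,u)\,ds=g(t,u,y\cdot n)$. Conversely, every smooth $g\ge0$ with compact support in the same range of $(t,u)$ arises in this way. The principal value integral of $K(y-y')$ over the line $y'\cdot n=s$ is $\pi\,\mathrm{sgn}(y\cdot n-s)\,n$. Hence
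\begin{equation}\label{F}
F(t,y)=-2\pi\int n\int_0^{y\cdot n}g(t,u,s)\,ds\,du.
\end{equation}
So $F$ is smooth and bounded, $F(t,0)=0$, and $|\nabla F|\le2\pi\varrho\le C/(1+|y|)$. Consequently
\begin{equation}\label{Flip}
|F(t,y)-F(t,y')|\le C|y-y'|/(1+|y|)\quad\text{for all }y,y'.
\end{equation}
The following lemma is where the attractive sign is essential.

\begin{lemma}\label{lem:real}
One can choose $b$ so that, on $[-10,10]^4$, the time-one map of $\ddot y=F(t,y)$ differs from $\Psi$ by a map bounded by $1/2$ and $1/2$-Lipschitz.
\end{lemma}

\begin{proof}
Consider the drifts $\mathsf D_s(y,u)=(y+su,u)$ and the kicks $\mathsf K_Q(y,u)=(y,u-Q(y))$. Call a kick focusing if $Q=(Q_1(y_1),Q_2(y_2))$, with $Q_i$ smooth, increasing and zero at $0$. The kick $\mathsf K=\mathsf K_{2y/s}$ is focusing. In each coordinate, $\mathsf K\mathsf D_s$ has trace $0$ and determinant $1$, so $(\mathsf K\mathsf D_s)^4=\mathrm{Id}$. Therefore
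$$\mathsf D_{1-4s}\,\mathsf K_{2y/s-h}\,\mathsf D_s(\mathsf K\mathsf D_s)^3=\mathsf D_{1-4s}\,\mathsf K_{-h}.$$
As $s\to0$, the right-hand side tends to $\Psi$ in $C^1_{\rm loc}$. Fix $s$ small. The left-hand side is then free motion during unit time, interrupted by four focusing kicks.

Replace each kick by the force $-\phi(t)Q(y)$, where $\phi\ge0$ is a smooth approximate Dirac mass. The time-one map converges in $C^1_{\rm loc}$ as $\phi$ concentrates. Once $\phi$ is fixed, each force $-\phi(t)Q_i(y_i)e_i$ is a $C^1_{\rm loc}$ limit of fields \eqref{F}. Indeed, take $g=\phi(t)\phi_i(u)Q_i'(s)/2\pi$, cut off for large $|s|$, where $\phi_i$ is a smooth probability density on admissible velocities for which $n$ is close to $e_i$.
\end{proof}

\subsection{Choice of the scales}
Set
$$L_k=25^k,\quad r_k=e^{-L_k},\quad D_k=\sqrt{r_k},\quad\om_k=r_k^{-1/10000}=r_{k-1}^{-1/400},\quad\sigma_k=\frac{r_k^7}{r_{k-1}},$$
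$$\tau_k=\sum_{j\ge0}2^{-|j-k|}\frac{L_j}{\sqrt{\Theta(L_j)}},\qquad\la_k=\frac{L_k}{\tau_k}.$$
The packet of level $k$ will have size $r_k$ and lie at distance $D_k$ from the finer ones. The beam will have speed $\la_k$ and density $\la_k^2$. Since \eqref{osgood} fails, $\sum\tau_k<\infty$. Moreover $1/2\le\tau_{k+1}/\tau_k\le2$, so
\begin{equation}\label{scales}
\la_k^2\le\Theta(L_k),\qquad12\le\la_{k+1}/\la_k\le50,\qquad L_k\tau_k^3\to\infty.
\end{equation}
Every fixed power of $L_k$, $\la_k$ or $1/\tau_k$ is $o(\om_k^{1/2})$; we use this without further mention.

Let $N_k$ be the least integer with $\sigma_{k+1}\Lambda^{N_k}\ge r_k^2$. As $\sigma_{k+1}=r_k^{174}$, we have $N_k\sim172L_k/\ln\Lambda$. We fix $\Lambda$ so large that, for large $k$,
$$N_k\le L_k,\qquad2^{N_k}\le c_0^{-N_k-1}\le\om_k^{1/2},$$
and then fix $b$ by Lemma \ref{lem:real}. Define the windows $I_k=[s_k,t_k]$ by
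$$t_k-s_k=N_k/\la_k\le\tau_k,\qquad s_k-t_{k+1}=\tau_k,\qquad\lim s_k=0.$$
We use the levels $k\ge k_0$, with $k_0$ large, and set $T=s_{k_0-1}$. From now on constants depend only on $\Lambda$, $b$ and $\Theta$, and $o(1)$ refers to $k_0\to\infty$, uniformly in everything else. In particular $T=o(1)$.

Errors will be measured by the increasing function $q$ with $q(0)=0$ and
$$q(t_{k+1})=r_k^{1/3}\sigma_{k+1},\qquad q(s_k)=r_k^{1/4}\sigma_{k+1},$$
such that $\ln q$ is affine between consecutive ones of these times. On $[t_{k+1},t_k]$ we have $q'/q\ge L_k/(12\tau_k)$ and $\ln(1/q)\le175L_k$. So $q'\ge q\ln(1/q)$, and
\begin{equation}\label{qbar}
\int_0^tq\le\bar q(t):=\frac{q(t)}{\ln(1/q(t))}.
\end{equation}
Finally we introduce the nominal displacement of the packet, a bound for its dipole, and the signal that it emits:
\begin{gather*}
a_k(t)=\sigma_{k+1}\Lambda^{\la_k(\min(t,t_k)-s_k)}\1_{\{t\ge s_k\}},\\
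P_k=\om_k^5r_k^2(q+r_k^3a_k),\qquad S_k(t)=\sigma_k(t-t_k)_+.
\end{gather*}
Comparing values at the two ends of $I_k$, we find $q\le r_k^{1/4}a_k$ and $r_k^5a_k\le\Lambda r_{k-1}^{2/3}q$ on $I_k$. Thus
\begin{equation}\label{aq}
q\le r_k^{1/4}a_k\ \text{ on }I_k,\qquad P_k\le r_{k-1}^{3/5}\,q\ \text{ on }[0,T].
\end{equation}

\subsection{The fixed point problem}
Fix $k_1>k_0$. Let $\mathcal S$ be the set of families $(G,H_{k_0},\dots,H_{k_1})$ of continuous vector fields on $[0,T]\times\R^2$ such that $|G|\le1$, $\Lip G(t,\cdot)\le1$, and
\begin{gather}
|H_k|\le r_k^{1/3},\quad|H_k(t,y)-H_k(t,y')|\le\frac{|y-y'|}{r_k}\ln\Big(e+\frac1{|y-y'|}\Big),\label{S1}\\
|H_k(t,y)|\le\frac q{L_k}+\frac{P_k}{(r_k+|y|)^2},\label{S2}\\
|H_k(t,y)-S_ke_1|\le\frac{S_k}5+\frac{\sigma_k}{L_k}+q\quad\text{if }|y-D_{k-1}e_2|\le\frac{D_{k-1}}{100}.\label{S3}
\end{gather}
This set is convex and closed under locally uniform convergence. It is not empty, because $H_k^*=S_k(t)\chi(y/2D_{k-1})e_1$ satisfies \eqref{S1}--\eqref{S3}, with $\chi$ the cutoff of Section \ref{sec1}. We always set $H_{k_1+1}=H^*_{k_1+1}$. This external force starts the process.

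Given an element of $\mathcal S$, we set $F_k(t,y)=\la_k^2r_kF(\la_k(t-s_k),y/r_k)\1_{I_k}(t)$ and
$$E^1=G+\sum_{k=k_0}^{k_1}F_k(t,x-c_k(t)),\qquad\delta E=\sum_{k=k_0}^{k_1+1}H_k(t,x-c_k(t)),$$
and $E^2=E^1+\delta E$. The centers $c_k$, $k_0\le k\le k_1+1$, solve the finite Lipschitz system
$$\ddot c_k=E^1(t,c_k),\qquad c_k(0)=e_2\sum_{j\ge k}D_j,\qquad\dot c_k(0)=0.$$
Both $E^i$ are log-Lipschitz and bounded by $2$, so they have classical measure preserving flows. By \eqref{Flip}, for all $x,x'$,
\begin{equation}\label{kappa}
|E^1(t,x)-E^1(t,x')|\le\kappa(t,x)|x-x'|,\quad\kappa=1+C\sum_j\frac{\la_j^2r_j\1_{I_j}(t)}{r_j+|x-c_j|}.
\end{equation}
As long as $|c_j-c_{j+1}-D_je_2|\le D_j/10$ for all $j$, we have $|\ddot c_k-\ddot c_{k+1}|\le2D_k$. To see this, use \eqref{Flip} for $F_j$ when $j<k$, and $|F_j|\le C\la_j^2r_j=o(D_k)$ when $j\ge k$. Since $T=o(1)$, a continuity argument gives
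\begin{equation}\label{centers}
c_j-c_k=D_j(e_2+o(1))\quad\text{on }[0,T],\text{ for }j<k.
\end{equation}

For level $k$ we use the coordinates $y=x-c_k(t)$, $u=v-\dot c_k(t)$. Let $Y^1(t)$ and $Y^2(t)$ be the trajectories of $E^1$ and $E^2$ in these coordinates, issued from the same point at $t=0$. Their difference $\xi=Y^2-Y^1$ satisfies
\begin{equation}\label{xi}
|\ddot\xi-\delta E(t,c_k+Y^2)|\le\kappa(t,c_k+Y^1)|\xi|.
\end{equation}
Fix a smooth $\varphi$ with $\1_{U_2}\le\varphi\le\1_{U_3}$, and let $z_n=(Y^1/r_k,\dot Y^1/\la_kr_k)$ at time $s_k+n/\la_k$. We define the beam and the packet, as functions of the initial point, by
$$f_k^{\rm b}=\frac{\la_k}{r_k}\int_{I_k}b\Big(\la_k(s-s_k),\frac{Y^1(s)}{r_k},\frac{\dot Y^1(s)}{\la_k}\Big)ds,\qquad f_k^{\rm p}=\theta_k\prod_{n=0}^{N_k}\varphi(z_n).$$
The constant $\theta_k$ is determined by
\begin{equation}\label{norm}
\iint e_1\cdot\dot\xi(t_k)\,f_k^{\rm p}=r_k^7.
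\end{equation}
Let $f_k^i(t)$ be the image of $f_k^{\rm b}+f_k^{\rm p}$ by the flow of $E^i$, and let $E_k^i(t,y)$ be its gravitational field at the point $c_k(t)+y$. We set
$$\tilde G(t,x)=\sum_{k=k_0}^{k_1}(E_k^1-F_k)(t,x-c_k(t)),\qquad\tilde H_k=E_k^2-E_k^1.$$

\begin{proposition}\label{prop:fix}
If $k_0$ is large enough, independently of $k_1$, the $\theta_k$ are well defined and positive, and $(\tilde G,\tilde H_{k_0},\dots,\tilde H_{k_1})\in\mathcal S$. Moreover $\sum_kf_k^i\le C$, and $f_k^i(t)$ has mass at most $r_k^{1/2}$ and is supported in $\{|x|,|v|\le3\la_k\}$.
\end{proposition}

The proof occupies the next three paragraphs, in which we fix $k$ and omit this index. We need two potential estimates. First, let $\rho^1,\rho^2$ be the images of one measure by two maps which differ by at most $\alpha$. Since $|K(z)-K(z')|=|z-z'|/(|z||z'|)$,
\begin{equation}\label{pot1}
|K*(\rho^1-\rho^2)(y)|\le C\int\frac{\alpha\,(\rho^1+\rho^2)(y')}{|y-y'|(|y-y'|+\alpha)}\,dy'.
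\end{equation}
Second, let $|\rho(y)|\le A/(1+|y|)$ and $0<\delta<1/2$. Splitting the singular integral at distances $\delta$ and $1$ gives
\begin{equation}\label{pot2}
\|\nabla K*\rho\|_{L^\infty}\le C\big(\delta\Lip\rho+A\ln(1/\delta)\big).
\end{equation}

\subsection{Estimates on the beam}

\emph{Step 1: density.} For $r\le R\le1$, call a trajectory $Y$ of $E^1$ \emph{$R$-fast} if at some time $s\in I$ it satisfies $|Y(s)|\le R$ and $\la-1\le|\dot Y(s)|\le2\la+1$. Its velocity varies by $o(1)$ on $[0,T]$. During the other windows we thus have $|Y|\ge c\la\tau\ge2$, and so
\begin{equation}\label{intkappa}
\int_0^T\kappa(t,c_k+Y)\,dt\le T+C\la r\ln(\la/r)+C\sum_j\la_j^2r_j=o(1).
\end{equation}
Let $Y'$ be any other trajectory of $E^1$. By \eqref{kappa} and \eqref{intkappa}, the phase space distance between $Y$ and $Y'$ varies by at most a factor $2$. If moreover $Y(t)=Y'(t)$, then for all $s$,
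$$|Y(s)-Y'(s)|\ge\tfrac12|t-s|\,|\dot Y(t)-\dot Y'(t)|.$$

Set $\Delta=R+|y|+\la\dist(t,I)$. We claim that
\begin{equation}\label{tube}
\big|\{u:\text{the trajectory through }(t,y,u)\text{ is $R$-fast}\}\big|\le C\la^2R/\Delta.
\end{equation}
This is clear if $\Delta\le4R$. Otherwise the passage time $s$ satisfies $\Delta/8\le\la|t-s|\le2\Delta$. Cover these times by $C\Delta/R$ intervals of length $R/\la$. By the previous inequality, the velocities $u$ corresponding to one interval lie in a disc of radius $C\la R/\Delta$. This proves \eqref{tube}.

The trajectories $Y^1$ of the beam are $Cr$-fast, and they spend a time $O(r/\la)$ in $\{|y|\le Cr\}$. Hence $f^{\rm b}\le C$. By Liouville's theorem its mass is at most $C\la^3r$. Under either flow its macroscopic density $\rho^{{\rm b},i}$ is at most $C\la^2$, and by \eqref{pot} its field is $o(r^{1/3})$.

\smallskip
\emph{Step 2: comparison with $F_k$.} Let
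$$\tilde\rho=\rho^{{\rm b},1}-\la^2\varrho(\la(t-s_k),y/r)\1_I(t).$$
By Step 1, $|\tilde\rho|\le C\la^2r/(r+|y|)$ and $\Lip\tilde\rho\le r^{-3}$. The second term of $\tilde\rho$ is obtained from the first by replacing the trajectories through $(t,y)$ by straight lines and freezing the time argument of $b$. If $|y|\le r^{3/4}$, only the times $|s-t|\le Cr^{3/4}/\la$ contribute, so the arguments of $b$ change by $O(r^{1/2})$. Thus $|\tilde\rho|\le C\la^2r^{1/2}$ there. We apply \eqref{pot2} with $A=C\la^2r^{1/4}$ and $\delta=r^4$. It shows that the field of $\rho^{{\rm b},1}$ differs from $F_k$ by an $r^{1/5}$-Lipschitz field.

\smallskip
\emph{Step 3: displacement.} We claim that on the beam
\begin{equation}\label{beta}
|\xi|+|\dot\xi|\le\beta:=C(\bar q+\om^5r^4a).
\end{equation}By \eqref{xi} and \eqref{intkappa}, it suffices to bound $\int_0^t|\delta E|$ along $Y^2$. Note that $|\xi|=o(1)$. When $|Y^1|\ge2$, the particle is at distance at least $1$ from all centers. Then $|\delta E|\le2q$ by \eqref{S2} and \eqref{aq}, and we use \eqref{qbar}.

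The remaining times lie in $(t_{k+1},s_{k-1})$. There $r^{175}\le q\le r^6$, so $r^{1/10}q\le\bar q$, and $a_j=0$ for $j<k$. Also $\beta\le r^5$, so by continuity we may assume that $|\xi|\le r$. The velocities in the support of $b$ make an angle at least $c$ with $\pm e_2$. By \eqref{centers}, with $s$ the passage time,
$$|c_k+Y^2-c_j|\ge c\,(\la|t-s|+D_{\min(j,k)}),\qquad j\ne k.$$
We now sum the terms of \eqref{S2}.
\begin{itemize}
\item The terms $q/L_j$ are covered by \eqref{qbar}. So are the dipole terms with $j<k$, which are at most $C\om_j^5r_jq$.
\item The dipole terms with $j>k$ have total time integral at most $C\sum_{j>k}P_j/D_k\le Cr^{1/10}q$.
\item The dipole term with $j=k$ has time integral at most $CP/r=C\om^5(rq+r^4a)$.
\end{itemize}
This proves \eqref{beta}.

\smallskip
\emph{Step 4: the contribution $H^{\rm b}$ of the beam to $\tilde H$.} We show that
\begin{equation}\label{Hb}
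|H^{\rm b}|\le\frac{2q}\om+\frac P{\om(r+|y|)^2},\qquad|H^{\rm b}|\le\frac q2\ \text{ if }|y|\ge\frac{D_{k-1}}2.
\end{equation}
If $q\ge r^{1/4}$, this follows from $|H^{\rm b}|\le r^{1/3}$. Otherwise let $R=C(r+\beta)$. By \eqref{beta} and Step 1, at time $t$ the beam is supported, in both solutions, on points whose $E^1$-trajectory is $R$-fast. So $\rho^{{\rm b},i}\le C\la^2R/\Delta$ by \eqref{tube}, and these densities vanish for $|y|\ge3\la$. Splitting \eqref{pot1} at $|y-y'|=\Delta/2$, we get
$$|H^{\rm b}|\le C\la^2\beta\ln(\la/\beta)\frac R\Delta\le o(\om)\,(q+\om^5r^4a)\frac R\Delta.$$
Here we used that $a$ is either $0$ or at least $r^{174}$.

If $r\le q\le r^{1/4}$, then $t>s_{k-1}$. Hence $\Delta\ge1$, and $|H^{\rm b}|\le\om r^{1/4}q$. If $q\le r$, then $R\le Cr$ and
$$|H^{\rm b}|\le\om\,\frac{rq+\om^5r^5a}{r+|y|}\le\frac q\om+\om^8r^5a+\frac P{\om(r+|y|)^2}.$$
By \eqref{aq}, $\om^8r^5a\le q/\om$. For $|y|\ge D_{k-1}/2$ the middle expression is at most $4\om r_{k-1}^{1/10}q\le q/2$. This proves \eqref{Hb}.

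\subsection{Estimates on the packet}

\emph{Step 1: size.} In the variables $(\la(t-s_k),y/r)$, the force on $I$ in the first solution is $F$ plus a $\la^{-2}$-Lipschitz field vanishing at $0$. By Lemma \ref{lem:real}, the maps $\Psi_n:z_n\mapsto z_{n+1}$ satisfy the assumptions of Lemma \ref{lem:map}. Hence
\begin{equation}\label{mass}
\la^2r^4\om^{-1/2}\le\iint\prod_n\varphi(z_n)\le C\la^2r^4.
\end{equation}
We consider trajectories on which this product is nonzero. We have $\kappa\le C\la^2$ on $I$. Outside $I$, \eqref{centers} gives $\kappa\le2$ within distance $D_k/4$ of $c_k$. It follows that $|Y^1|+|\dot Y^1|\le C\la r$ on $[0,T]$. It also follows that the product, transported by the first flow to any time, has Lipschitz constant at most $r^{-C}$.

As long as $|\xi|\le r$, \eqref{S2}, \eqref{aq} and \eqref{centers} give along $Y^2$
\begin{equation}\label{force1}
|\delta E|\le2q/r+\om^5r^3a.
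\end{equation}
For $t\le t_k$ we can be more precise. The levels $j<k$ have $a_j=0$, and together with the levels $j\ge k+2$ they contribute at most $q$. For level $k+1$ we use \eqref{S3}. Writing $\sigma'=\sigma_{k+1}$, we obtain
\begin{equation}\label{force2}
|\delta E-S_{k+1}e_1|\le\frac{S_{k+1}}5+\frac{\sigma'}L+3\om^5(q+r^3a).
\end{equation}
The bounds below show that $|\xi|=o(r)$ while $q\le r^{5/2}$. By continuity, \eqref{force1} and \eqref{force2} are valid in this range, which contains $[0,t_k]$.

\smallskip
\emph{Step 2: amplification.} Let $\zeta_n=(\xi,\dot\xi/\la)$ at time $s_k+n/\la$, and let $x_n$ be its first coordinate. On $[0,s_k]$ we have $\kappa\le2$, $a=0$ before the endpoint, and $q\le r^{1/4}\sigma'$. By \eqref{scales}, the last two terms of \eqref{force2} are then $o(\sigma'\tau^3)$. Integrating \eqref{xi}, we find $|\xi|\le C\sigma'\tau^3$ on $[0,s_k]$, and
$$\Big|\xi(s_k)-\frac{\sigma'\tau^3}6e_1\Big|\le\Big(\frac15+o(1)\Big)\frac{\sigma'\tau^3}6,\qquad|\dot\xi(s_k)|\le C\sigma'\tau^2.$$
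Hence $\zeta_0\in\mathcal C$ and $\sigma'\tau^3/12\le x_0\le\sigma'\tau^3/3$.

Assume that $\zeta_n\in\mathcal C$ and $(\Lambda/2)^n\le x_n/x_0\le(2\Lambda)^n$. Then
\begin{equation}\label{xn}
\om^{-1}a\le x_n\le\om^{1/2}a\quad\text{at time }s_k+n/\la.
\end{equation}
During the next period, \eqref{force2} and \eqref{aq} give $|\delta E|\le C(\sigma'\tau+\om^5r^{1/4}a)$. The effect of this force on $\zeta_{n+1}$ is at most
$$C\la^{-2}(\sigma'\tau+\om^5r^{1/4}a)=o(x_n),$$
because $\la^{-2}\sigma'\tau=\sigma'\tau^3/L^2$. Lemma \ref{lem:map}(ii), applied to $\zeta_n/r$, therefore yields
\begin{equation}\label{cone}
|\zeta_{n+1}-\Lambda x_n(e_1,e_1)|_\infty\le\Lambda x_n/40.
\end{equation}
So the assumption propagates up to $n=N$. During each period $|\xi|+|\dot\xi|/\la\le Cx_n$.

Let $\nu=e_1\cdot\dot\xi(t_k)$. By \eqref{cone} and \eqref{xn}, $\nu\ge\la x_N/2\ge r^2/\om$. By \eqref{mass}, the constant $\theta$ in \eqref{norm} is well defined, and $0<\theta\le\om^2r$.

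After $t_k$ we have $\kappa\le2$ again, and we integrate \eqref{xi} using \eqref{force1} and \eqref{qbar}. Note that $|e_2\cdot\dot\xi(t_k)|\le\nu/39$ and $\om^5r^3a\le\nu/\la$. Altogether, at all times at which $q\le r^{5/2}$,
\begin{gather}
|\xi|+|\dot\xi|\le\alpha:=C\bar q/r+\om a=o(r),\label{alpha}\\
|\xi-(t-t_k)_+\nu e_1|\le\tfrac1{30}(t-t_k)_+\nu+C\nu/\la+Cq/r.\label{drift}
\end{gather}

\smallskip
\emph{Step 3: the contribution $H^{\rm p}$ of the packet to $\tilde H$.} The packet has mass at most $\om^3r^5$. Its velocities are bounded by $1$ in both solutions, so its field is at most $\om^3r^3$ by \eqref{pot}. In the first solution its density is at most $C\theta\la^2r^2$, and \eqref{pot2} shows that its field is $r$-Lipschitz. We show that
\begin{equation}\label{Hp}
|H^{\rm p}|\le\frac q\om+\frac P{\om(r+|y|)^2},\qquad|H^{\rm p}-Se_1|\le\frac S5+\frac\sigma L+\frac q2,
\end{equation}
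the second bound being for $y$ as in \eqref{S3}. If $q\ge r^{5/2}$, both follow from $|H^{\rm p}|\le2\om^3r^3$ and $S\le\sigma\le r^6$.

Let $q\le r^{5/2}$. By \eqref{alpha}, the densities of the packet in both solutions are at most $C\theta\la^2r^2$ and are supported in $\{|y|\le C\la r\}$. So \eqref{pot1} gives
$$|H^{\rm p}|\le\frac{C\theta\la^4r^4\,\alpha\ln(1/\alpha)}{(r+|y|)^2}\le\frac{\om^4(r^4q+r^5a)}{(r+|y|)^2},$$
which implies the first bound. For $y$ as in \eqref{S3} we write
$$H^{\rm p}(t,y)=\iint\!\int_0^1\nabla K(y-Y^1-s\xi)\,\xi\,ds\,f^{\rm p}.$$
The matrix $r_{k-1}\nabla K(y-Y^1-s\xi)$ is within $1/40$ of $\nabla K(e_2)=\mathrm{diag}(1,-1)$. We insert \eqref{drift} and \eqref{norm}, and obtain
$$|H^{\rm p}-Se_1|\le\frac S5+\frac{C\sigma}\la+\frac{C\om^3r^4q}{r_{k-1}}.$$
Since $\la=L/\tau$ and $\tau=o(1)$, the second bound follows.

\subsection{Proof of Proposition \ref{prop:fix}}
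The bounds on masses and supports were obtained above. The beams have disjoint velocity supports by \eqref{scales}, and $\sum\theta_k\le1$. Hence $\sum_kf_k^i\le C$.

The field $E_k^1-F_k$ is bounded by $r_k^{1/3}$ and is $(r_k^{1/5}+r_k)$-Lipschitz, so $\tilde G$ is admissible. The fields $E_k^i$ are $o(r_k^{1/3})$, and they are generated by densities bounded by $C\la_k^2$ in $L^1\cap L^\infty$. The standard log-Lipschitz estimate then gives \eqref{S1}. Finally, \eqref{S2} and \eqref{S3} follow by adding \eqref{Hb} and \eqref{Hp}. \qed

\subsection{Proof of Theorem \ref{thm4}}
For fixed $k_1$, the map of Proposition \ref{prop:fix} is continuous on $\mathcal S$. Indeed the fields are uniformly log-Lipschitz, so the centers and the flows depend continuously on them. The same is then true of $\theta_k$ and of the transported densities, which are bounded and have bounded supports. The image of the map is equicontinuous in $(t,x)$, by \eqref{pot1} and the bound on the velocities. The Schauder-Tychonoff theorem provides a fixed point.

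At this fixed point, $f^1=\sum_kf_k^1$ solves \eqref{VP}. The function $f^2=\sum_kf_k^2$ has the same initial datum, and it solves \eqref{VP} with the additional force $H^*_{k_1+1}(t,x-c_{k_1+1})$. At $t=T$ and $x=c_{k_0}(T)+D_{k_0-1}e_2$, the bounds \eqref{S2} and \eqref{S3} give
\begin{equation}\label{gap}
|E^2-E^1|\ge\frac45\sigma_{k_0}\tau_{k_0-1}-\frac{\sigma_{k_0}}{L_{k_0}}-2q(T)\ge\frac12\sigma_{k_0}\tau_{k_0-1}.
\end{equation}

We now fix $k_0$ and let $k_1\to\infty$. The additional force tends to zero uniformly. Each level is bounded, has bounded support and has an equicontinuous field, uniformly in $k_1$. The masses and the fields of the levels are dominated by the summable sequence $r_k^{1/3}$. Along a subsequence, the common initial data and the $f^i$ therefore converge weakly-$*$, and the $E^i$ converge locally uniformly to the fields of the limits. We obtain two weak solutions with the same datum $f_0$. They are distinct, because the points in \eqref{gap} stay bounded.

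It remains to check \eqref{cond} and \eqref{moments}. Given $p\ge1$, choose $j$ with $L_j\le p<L_{j+1}$. By Proposition \ref{prop:fix} and \eqref{scales},
$$\|\rho^i(t)\|_{L^p}\le C\sum_k\la_k^2e^{-L_k/2p}\le C\la_j^2\le C\Theta(p).$$
Here the terms $k\le j$ form a geometric sum, and for $k>j$ we used $\la_k\le50^{k-j}\la_j$ and $L_k/p\ge25^{k-j-1}$. In the same way,
$$\Big(\iint|v|^pf_0\Big)^{1/p}\le3\sum_k\la_ke^{-L_k/2p}\le C\sqrt{\Theta(p)}.$$
The proof is complete. \qed

\end{document}
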